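\documentclass[preprint,amsmath,amssymb]{revtex4}

\newcommand{\Lb}{\underline{L}}
\newcommand{\thb}{\underline{\theta}}
\newcommand{\chb}{\underline{\chi}}
\newcommand{\fb}{\underline{f}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Mink}{\mathbb{R}^{3,1}}
\newcommand{\Ql}{Q^{\rm lin}}

\begin{document}

\title{Existence, positivity and uniqueness of quasilocal\\
conserved quantities on convex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a closed formula for the energy-momentum, angular momentum and
center of mass of any spacelike 2-sphere whose outgoing null second
fundamental form is positive definite. These quantities are exactly
conserved along null hypersurfaces that no matter or radiation crosses,
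and they agree with special relativity to first order. We prove that these
two properties, together with smoothness and covariance, determine the
quasi-local mass and spin uniquely. Under the dominant energy condition the
energy-momentum is future timelike unless the enclosed region is flat. The
angular momentum is the Komar integral in axial symmetry. It tends to the
ADM value at spatial infinity under parity conditions, and to the
supertranslation-invariant angular momentum at null infinity, where the
limit exists even without peeling.
\end{abstract}

\maketitle

\section{Introduction}

In special relativity, the ten Killing fields of $\Mink$ give a bounded
system its energy, momentum, angular momentum and center of mass. These
Noether charges change only when something crosses the boundary of the
system. A curved spacetime usually has no Killing field, and its
gravitational field has no energy density. The first two problems on
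Penrose's list \cite{Penrose} ask for a substitute, namely an
energy-momentum and an angular momentum attached to a spacelike 2-surface.
The many proposals, including Penrose's own \cite{Penrose2}, are surveyed in
\cite{Szabados}. Chen, Wang and Yau \cite{CWY,CWY2} obtained all ten
quantities from the optimal isometric embeddings of \cite{WY}. Their
definition requires a solution of a nonlinear system for which no general
existence or uniqueness theorem is available, and their conservation law has
error terms that disappear only at infinity. The Wang--Yau mass can also
vanish on a curved region \cite{Chow}, as can the Dougan--Mason mass
\cite{DM,Szabados2}. More fundamentally, no principle has singled out one
definition. The Bondi mass has an axiomatic characterization at null
infinity \cite{CJM}, but inequivalent angular momenta compete even there
\cite{COS}.

This paper answers both questions of Penrose for spheres that are convex
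with respect to one null normal, and shows that the answer is forced by
conservation and by special relativity. The third fundamental form of such a
sphere is a Riemannian metric, and its conformal group serves as the Lorentz
group. We write the ten charges as integrals over the sphere. We prove that
they are conserved (Theorem 1), have the correct weak field limit
(Theorem 2), satisfy a positive mass theorem with full rigidity (Theorem 3),
and are unique (Theorem 4). Positivity, the Komar formula and the values at
infinity (Theorems 5 and 6) are not among the axioms. They follow from them.

The closest earlier work is that of Helfer \cite{Helfer}. To estimate total
charges from numerical data, he continued a large sphere to null infinity
along a fictitious null hypersurface with $\Psi_0=0$, and evaluated the Bondi
energy-momentum and a twistorial angular momentum, partly in a small shear
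approximation. That continuation is the idea behind our formula, and our
energy-momentum is the exact form of the one he considered. The positivity
proof uses Witten's method \cite{Witten} with boundary conditions of the kind
found in \cite{LV,GHHP,DM,Bergqvist}. The term coupling the mass aspect to a
shear potential is modeled on the formulas at null infinity in
\cite{KWY,CWWY,COS}. Integrals of the normal connection against conformal
Killing fields appear in \cite{Rizzi,Korzynski}.

\section{Definition and first properties of the charges}

Let $\Sigma$ be a spacelike 2-sphere in a time oriented spacetime of signature
$(-+++)$, with connection $\bar\nabla$ and Einstein tensor $G=8\pi T$. Let
$\sigma$ be the induced metric, and let $L,\Lb$ be future null normals with
$\la L,\Lb\ra=-2$. Put
\[
\chi(v,v')=\la\bar\nabla_vL,v'\ra,\qquad \theta=\tr_\sigma\chi,\qquad
\zeta(v)=\tfrac12\la\bar\nabla_vL,\Lb\ra,
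\]
and define $\chb,\thb$ from $\Lb$ in the same way. We call
$(\sigma,\chi,\zeta,\thb)$ the \emph{datum} of $\Sigma$. Replacing $L$ by $aL$
with $a>0$ changes it to $(\sigma,a\chi,\zeta-d\log a,\thb/a)$. The data used
in \cite{CWY} amount to $(\sigma,\theta,\zeta,\thb)$, so the shear of $L$ is
the only addition.

\textit{Definition 1 - $\Sigma$ is convex if $\chi$ is positive definite. An
observer is a scaling of $L$ for which the metric
$\gamma=\chi\sigma^{-1}\chi$ has Gauss curvature one.}

No condition is placed on $\thb$ or on the Gauss curvature $K_\sigma$.
Reversing the time orientation, we may also use a past directed $L$. This
covers the round spheres on and inside a Schwarzschild horizon, and their
perturbations.

Since $\gamma$ scales by $a^2$, observers exist by the uniformization theorem.
Fix one. Derivatives and inner products on $\Sigma$ refer to $\gamma$ unless
they carry the subscript $\sigma$, and $\gamma$ identifies vectors with
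one-forms. The area forms of $\gamma$ and $\sigma$ are $d\omega$ and $dA$, and
$\star$ is rotation by a right angle. Let $\V$ be the four-dimensional space of
functions $u$ whose Hessian is pure trace. For $u\in\V$ the expression
$[u]=u^2+u\Delta u-|du|^2$ is constant. It is a Lorentzian quadratic form,
whose future cone consists of the nonnegative $u$. The other observers are
$L/u$ with $u\in\V$, $u>0$, $[u]=1$. A quantity has \emph{weight} $k$ if it is
multiplied by $a^k$ under a change of observer $L\to aL$. Elements of $\V$ are
given weight one. The conformal Killing fields $Y$ of $\gamma$ form a Lorentz
algebra $\g$, which acts on functions of weight one by
\[
Y\cdot f=Y(f)-\tfrac12f\dv Y .
\]
Thus $\g\ltimes\V$ is a Poincar\'e algebra attached to $\Sigma$.

Let $R=\gamma^{-1}\chi$, and write $R=\bar R+S$ with $\bar R=\frac12\tr R$. Put
$D=\det R$ and $A=\tr R-R=DR^{-1}$. Then $\sigma=\gamma(R\,\cdot,R\,\cdot)$,
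$dA=D\,d\omega$ and $\theta=\tr R/D$. For a one-form $\beta$ we have
$D\dv_\sigma\beta=\dv(DR^{-2}\beta)$. Define
\[
w=\dv A,\qquad \zeta_0=R^{-1}w,\qquad
\thb_0=2\dv_\sigma w-\theta(1+|\zeta_0|^2).
\]
We shall see that $\zeta_0$ and $\thb_0$ are the values of $\zeta$ and $\thb$
in flat spacetime.

\textit{Lemma 1 - Let $e_i$ be a local $\gamma$-orthonormal frame and
$\Gamma=\sum(\dv e_i)e_i$. Let $\Gamma_\sigma$ be the corresponding vector field
for the $\sigma$-orthonormal frame $R^{-1}e_i$. Then, for $u\in\V$,
\begin{align}
&D(\dv_\sigma\chi-d\theta)=w,\label{codazzi}\\
&D\,\Gamma_\sigma=\Gamma+\zeta_0,\qquad DK_\sigma=1-\dv\zeta_0,\label{gauss}\\
&u^2\thb_0=2u\dv_\sigma(uw+R\,du)-\theta\big([u]+|u\zeta_0+du|^2\big).
\label{boost}
\end{align}
Identity \eqref{codazzi} holds for every scaling of $L$.}

\textit{Proof.} The endomorphism $\sigma^{-1}\chi-\theta$ equals $-R/D$.
Its $\sigma$-divergence, multiplied by $D$, is
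$-\dv R+\frac12\tr(R^{-1}\nabla R^2)=w$. Next,
$D\dv_\sigma(R^{-1}e_i)=\dv(Ae_i)=\la w,e_i\ra+\tr(A\nabla e_i)$. Write
$\nabla e_1=\beta\otimes e_2$ and $e_2=\star e_1$. Then $\Gamma=-\star\beta$ and
$\sum\tr(A\nabla e_i)e_i=-\star A\beta=R\,\Gamma$. This gives the first formula
in \eqref{gauss}. The second is its divergence, because
$K_\sigma=-\dv_\sigma\Gamma_\sigma$. Finally, \eqref{boost} follows by expanding,
using $\dv(A\,du)=\la w,du\ra+\bar R\Delta u$ and
$1+DR^{-2}=(\tr R)R^{-1}$. \hfill$\square$

Write $R_s=R+s$. The \emph{aspects} of $\Sigma$ are
\begin{equation}\label{aspects}
\begin{split}
j&=D(\zeta-\zeta_0),\qquad \mu=\tfrac12D(\thb-\thb_0),\\
m&=\mu-\dv(R^{-1}j)+\la R^{-1}j,\zeta_0\ra
+\int_0^\infty\frac{|R_s^{-1}j|^2}{\det R_s}\,ds .
\end{split}
\end{equation}
By \eqref{codazzi}, $(\theta-\sigma^{-1}\chi)\zeta_0=\dv_\sigma\chi-d\theta$,
so $\zeta_0$ transforms like $\zeta$. By \eqref{boost}, $\thb_0$ transforms like
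$\thb$ under a change of observer. Hence $j$ has weight $-2$ and $\mu$ has
weight $-3$. The terms in $d\log a$ cancel between the second and third terms
of $m$, so $m$ has weight $-3$ as well.

As a bilinear form, $S$ has weight one. Like every trace-free symmetric tensor
on the round sphere, it decomposes as
$S=(\nabla^2f)^\circ+\star(\nabla^2\fb)^\circ$, where $\circ$ denotes the
trace-free part. The potentials $f,\fb$ have weight one and are unique modulo
$\V$. They satisfy
\begin{equation}\label{divS}
2\dv S=d(\Delta+2)f+\star d(\Delta+2)\fb .
\end{equation}
Since $w=d\bar R-\dv S$, we have $dw=0$ exactly when $\fb\in\V$. The possible
choices of $f$ form an affine space over $\V$. This is the Minkowski space of
$\Sigma$, and we call a choice of $f$ an \emph{origin}.

\textit{Definition 2 - The charge of a convex sphere for $(Y,u)\in\g\ltimes\V$,
about the origin $f$, is $Q(Y,u)=M(Y)+P(u)$, where
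\begin{equation}\label{Q}
P(u)=\frac1{8\pi}\int_\Sigma mu\,d\omega,\qquad
M(Y)=\frac1{8\pi}\int_\Sigma m\,(Y\cdot f)\,d\omega-\frac{I(Y)}{8\pi},
\end{equation}
and $I(Y)=\int_\Sigma\big(\zeta(Y)+\frac12\dv Y\big)\,dA$.}

These integrals do not depend on the observer. In fact, for any vector field
$Y$, the integral $I(Y)$ is unchanged by every rescaling of $L$. Moving the
origin to $f+b$ adds $P(Y\cdot b)$ to $M(Y)$, which is the law of special
relativity. Signs are chosen so that $Q$ corresponds to $\int T(K,n)$, for a
Killing field $K$ and a future unit normal $n$. The angular momentum for a
rotation $Y$ is therefore $-M(Y)$. When $P$ is timelike, its length is the
\emph{mass}. The \emph{center of mass} is then the line of origins at which $M$
vanishes on the boosts of the rest frame, and the \emph{spin} is the length of
the angular momentum there.

The identity $D\zeta_0=A\dv A=\bar R\,d\bar R-\dv(\bar RS)+S\dv S$, together
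with $D=\bar R^2-\frac12|S|^2$, gives for every vector field $Y$
\begin{equation}\label{I}
I(Y)=\int_\Sigma\Big\{\big(j+S\dv S+\tfrac14d|S|^2\big)(Y)
+\bar R\la S,\nabla Y\ra\Big\}\,d\omega .
\end{equation}
The last term vanishes for $Y\in\g$. So $Q$ depends only on $(\gamma,S,j,m)$.

The charges depend smoothly on the datum in $C^k$, for large $k$, once the
observer, basis and origin are chosen smoothly. Indeed, the conformal map to
$S^2$, normalized at three points, is a smooth function of the datum in
H\"older norms by the implicit function theorem. It determines $\gamma$, $\V$
and $\g$, and $f$ then solves a linear elliptic equation with kernel $\V$.

\textit{Lemma 2 - A convex datum is induced by an immersion into $\Mink$ if and
only if $j=0$, $m=0$ and $\fb\in\V$. In that case $Q=0$.}

\textit{Proof.} For a convex immersion $X$ with time component $t$, take
$L=(1,\nu)$ with $|\nu|=1$. Then $\gamma=|d\nu|^2$, so $L$ is an observer. The
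function $f=\la X,L\ra$ satisfies $df=\la X,dL\ra$, whence
\begin{equation}\label{flat}
X=(t,(f+t)\nu+\nabla f),\qquad dX=dL\circ R+L\,dt,\qquad R=\nabla^2f+f+t .
\end{equation}
Thus $\fb\in\V$, $w=dt$ and $\zeta=R^{-1}dt=\zeta_0$. The time component of
$\Lb$ is $1+|dt|_\sigma^2$, so the time component of
$\Delta_\sigma X=\frac12(\theta\Lb+\thb L)$ gives $\thb=\thb_0$. Conversely, if
$\fb\in\V$, the last equation in \eqref{flat} defines $t$. The first then
defines an immersion with datum $(\sigma,\chi,\zeta_0,\thb_0)$.

To compute $I(Y)$ we may, by \eqref{I}, replace $t$ with a large constant. Then
$\zeta=0$, and $\dv Y$ is a linear function of the unit normal $\nu$ of a closed
surface in $\mathbb R^3$. Its integral is zero. \hfill$\square$

In $\Mink$, the Killing field $K=\Lambda X+b$ corresponds to the pair $(Y,u)$
given by $\Lambda L=dL(Y)-\frac12(\dv Y)L$ and $u=-\la b,L\ra$. Note that
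$-\la K,L\ra=u+Y\cdot f$.

On an orbit of a spherical symmetry, of area radius $r$, we have $R=r$ and
$j=0$. The energy is the Misner--Sharp energy
$\frac r2(1+\frac14r^2\theta\thb)$. If $\Sigma$ is invariant under an axial
Killing field $Y$, we can choose an invariant observer and origin by averaging.
Then $\dv Y=0$ and $Y\cdot f=0$, so $-M(Y)=\frac1{8\pi}\int\zeta(Y)\,dA$. This
is the Komar angular momentum.

\section{An exact conservation law}

Let $\N$ be a null hypersurface generated by an affinely parametrized
$L=\partial_s$, and let $\alpha(v,v')=\la\mathrm{Rm}(v,L)L,v'\ra$ be its tidal
curvature. The level sets of $s$ obey the standard structure equations
\cite{CK,GJ}
\begin{equation}\label{structure}
\begin{split}
\partial_s\sigma&=2\chi,\qquad \partial_s\chi=\chi\sigma^{-1}\chi-\alpha,\\
(\partial_s+\theta)\zeta&=\dv_\sigma\chi-d\theta-G(L,\cdot),\\
(\partial_s+\theta)\thb&=-2K_\sigma-2\dv_\sigma\zeta+2|\zeta|_\sigma^2+G(L,\Lb).
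\end{split}
\end{equation}

\textit{Definition 3 - $\N$ is flux-free if $\alpha$ and the spacetime covector
$G(L,\cdot)$ vanish along it.}

The second condition says that no matter crosses $\N$. The first says the same
of gravitational radiation, since the trace-free part of $\alpha$ is $\Psi_0$.
Any family of data with $\partial_s\sigma=2\chi$ is induced on $\{\rho=0\}$ by a
metric
\begin{equation}\label{gnc}
2\,ds\,(d\rho+2\rho\,\zeta)+\sigma-\rho\,\chb+O(\rho^2),\qquad
\tr_\sigma\chb=\thb .
\end{equation}
The solution of \eqref{structure} found below therefore shows that every convex
datum lies on a flux-free hypersurface extending to all $s\ge0$.

\textit{Theorem 1 - If one cut of a flux-free null hypersurface is convex, then
all its cuts are convex and have the same $(\gamma,S,j,m)$. In particular they
have the same ten charges.}

\textit{Proof.} Choose an observer on the convex cut $s=0$. The first line of
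\eqref{structure} gives $\partial_s\gamma=0$ and $\partial_sR=1$. The operator
$R$ stays positive because $\sigma$ is nondegenerate. So $S$ and $w$ are
constant in $s$. By \eqref{codazzi},
$\partial_s(D\zeta)=w=\partial_s(Aw)$, and $j$ is constant. From
\[
\partial_s(DR^{-2})=R^{-1}-DR^{-3},\qquad \partial_s(\bar RR^{-2})=-DR^{-4}
\]
and \eqref{gauss} we obtain
\[
\partial_s(\tfrac12D\thb_0)=\dv\big((R^{-1}-DR^{-3})w\big)-1+D|R^{-2}w|^2
=D\big(-K_\sigma-\dv_\sigma\zeta_0+|\zeta_0|_\sigma^2\big).
\]
Subtracting this from the last equation of \eqref{structure} leaves
\[
\partial_s\mu=-\dv(R^{-2}j)+2\la R^{-3}j,w\ra+|R^{-1}j|^2/D .
\]
The derivatives of the other three terms of $m$ cancel these three terms.

Now consider a cut $s=\varphi(x)$, whose quantities we mark with a prime.
Compare it at each point with the level set through that point. Its second null
normal is $\Lb+2\nabla_\sigma\varphi+|d\varphi|_\sigma^2L$, and on any null
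hypersurface
\begin{equation}\label{cut}
\zeta'=\zeta+R^{-1}d\varphi,\qquad
\thb'=\thb+2\Delta_{\sigma'}\varphi-4\la\zeta,d\varphi\ra_\sigma
-\theta|d\varphi|_\sigma^2 .
\end{equation}
Here $w'=w+d\varphi$, and
$\dv_{\sigma'}w=\dv_\sigma w+\la(R^{-1}/D-R^{-3})w,d\varphi\ra$. Since
$\theta R^{-2}=R^{-1}/D+R^{-3}$, the pair $(\zeta_0,\thb_0)$ also obeys
\eqref{cut}. Therefore $j'=j$ and $\mu'=\mu-2\la R^{-2}j,d\varphi\ra$. The second
and third terms of $m$ each increase by $\la R^{-2}j,d\varphi\ra$, and the fourth
is unchanged. Hence $m'=m$. \hfill$\square$

\section{Consistency with special relativity}

Let $h$ be a perturbation of the metric of $\Mink$, with linearized Einstein
tensor $8\pi\dot T$. For a Killing field $K$, the Noether charge $\Ql(h,K)$
inside a sphere $\Sigma$ is the flux of $\dot T(K,\cdot)$ through any
hypersurface bounded by $\Sigma$. We use the following standard fact \cite{AD}.
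The flux is the integral over $\Sigma$ of a two-form built from $K$ and the
1-jet of $h$, whose exterior derivative is the flux density. This integral is
gauge invariant.

\textit{Theorem 2 - Let $\Sigma\subset\Mink$ be convex, and let $g_\epsilon$ be a
family of metrics starting at the flat one, with derivative $h$. Then
$\frac{d}{d\epsilon}\big|_{0}Q(K)=\Ql(h,K)$ for every Killing field $K$.}

\textit{Proof.} As $Q=0$ at $\epsilon=0$, the left side does not depend on how
the Poincar\'e algebras are identified. Spatial translations and rotations of
the various inertial frames span the Poincar\'e algebra. We may thus assume that
$K$ is tangent to the hyperplanes $t=\text{const}$.

Put $g_\epsilon$ in the form \eqref{gnc} by Gaussian null coordinates based on
$\Sigma$. Redefine $\sigma,\zeta,\chb$ for $s>0$, without changing $g_0$ or the
1-jet on $\Sigma$, so that $\{\rho=0\}$ is flux-free for every $\epsilon$.
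Neither side changes. By Theorem 1 and Stokes' theorem, we may now move $\Sigma$
along this hypersurface into a hyperplane $t=t_0$.

There the background has $w=\zeta=0$ and $\theta+\thb=0$. Put
$U=-\la K,L\ra$. Differentiation gives $dU=R(Y-K^\top)$, where $K^\top$ is the
part of $K$ tangent to $\Sigma$. Let $n$ be the future unit normal of the slice,
$k=\la\bar\nabla n,\cdot\ra$, and $\nu$ the outward normal of $\Sigma$. For
$L=n+\nu$ we have $\zeta=-k(\nu,\cdot)$ and $\theta+\thb=2\tr_\Sigma k$. The
momentum constraint $\dv k-d\tr k=8\pi T(n,\cdot)$ gives
\begin{equation}\label{lin}
8\pi\Ql(h,K)=\int_\Sigma\big\{\tfrac12U\,\delta(\theta+\thb)
-\delta\zeta(K^\top)\big\}\,dA .
\end{equation}
This is unchanged by first order rescalings of $L$, because
$\dv_\sigma K^\top=U\theta$. It is also unchanged by reparametrizations of
$\Sigma$. So we may keep $\gamma$ fixed. Then
\begin{equation}\label{dm}
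\delta m=\tfrac12D\,\delta(\theta+\thb)-\dv(DR^{-2}\delta w)
-\dv\big(A(\delta\zeta-R^{-1}\delta w)\big),
\end{equation}
and the terms in $\delta w$ cancel. Also $\dv Y=0$, so
$\delta I(Y)=\int\delta\zeta(Y)\,dA$. Consequently
$8\pi\,\delta Q=\int U\delta m\,d\omega-\delta I(Y)$ equals \eqref{lin}.
\hfill$\square$

In normal coordinates at a point $p$ of any spacetime, the rescaled metric
$r^{-2}g$ is flat up to $r^2h+O(r^3)$. Theorem 2 then gives the small sphere
limit. For $\exp_p(r\Sigma)$, the energy-momentum is $r^3$ times the flux of the
constant tensor $T_p$ through the region bounded by $\Sigma$, up to $O(r^4)$.

\section{Positivity of the energy-momentum}

Let $\Omega$ be a compact, connected, orientable spacelike hypersurface with
future unit normal $n$, along which the dominant energy condition holds. Let
$\nu$ be the outward normal of $\partial\Omega$, and let $\theta,\thb$ be the
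expansions of $n+\nu$ and $n-\nu$. We assume that one boundary component
$\Sigma$ is a sphere, convex with respect to $n+\nu$. Other components,
representing black or white holes, are allowed if each of them satisfies either
$\thb\le0$ or $\theta\ge0$.

\textit{Theorem 3 - For every future causal $u\in\V$,
\begin{equation}\label{pos}
P(u)\ge\frac1{8\pi}\int_\Sigma\kappa\,|j|^2u\,d\omega\ge0,\qquad
\kappa=\int_0^\infty\frac{ds}{(\tr R_s)^2\det R_s}.
\end{equation}
Either $P$ is future timelike, or else $Q=0$, $\partial\Omega=\Sigma$, and the
spacetime curvature vanishes along $\Omega$.}

\textit{Proof.} Let $v\cdot$ denote the Hermitian Clifford multiplication on
two-component spinors of $\Omega$, with $v\cdot v\cdot=|v|^2$. Put
$\hat\nabla_v=\nabla^\Omega_v+\frac12k(v)\cdot$ and
$\mathcal W=\sum e_i\cdot\hat\nabla_{e_i}$. On the boundary write
$\psi=\lambda+\lambda'$, with $\nu\cdot\lambda=-\lambda$ and
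$\nu\cdot\lambda'=\lambda'$. Witten's identity \cite{Witten,GHHP} reads
\begin{equation}\label{witten}
\begin{split}
\int_\Omega|\hat\nabla\psi|^2&-|\mathcal W\psi|^2+\tfrac12G(n,\xi_\psi)\\
&=\int_{\partial\Omega}\tfrac12\thb|\lambda|^2-\tfrac12\theta|\lambda'|^2
-2\,\mathrm{Re}\la\lambda',\mathcal D\lambda\ra .
\end{split}
\end{equation}
Here $\xi_\psi$ is the future null vector of $\psi$, and
$\mathcal D=\sum e_a\cdot(\nabla^\sigma_a+\frac12\zeta_a)$, summed over a
$\sigma$-orthonormal frame.

Prescribe $\lambda$ on $\Sigma$. On each other component impose $\lambda'=0$ if
$\thb\le0$, and $\lambda=0$ otherwise. These local boundary conditions are
elliptic, so $\mathcal W\psi=0$ is solvable if the adjoint problem has only the
zero solution \cite{BC}. The adjoint problem is Witten's equation for $-k$, with
the complementary homogeneous boundary conditions. For it, the boundary integrand
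in \eqref{witten} is $-\frac12\theta|\lambda|^2+\frac12\thb|\lambda'|^2\le0$.
Since $\theta>0$ on $\Sigma$, a solution is parallel and vanishes on $\Sigma$,
hence everywhere. So $\psi$ exists. Completing the square in $\lambda'$ gives
\begin{equation}\label{B}
B(\lambda):=\int_\Sigma\Big(\frac{2|\mathcal D\lambda|^2}{\theta}
+\frac{\thb|\lambda|^2}2\Big)dA\ \ge\ \int_\Omega|\hat\nabla\psi|^2 .
\end{equation}
$B$ is invariant under $L\to aL$, $\lambda\to\sqrt a\,\lambda$, so we may pass to
an observer. Where $\lambda\neq0$, its square is a tangent vector and determines
a $\sigma$-orthonormal frame. In terms of that frame,
\[
\mathcal D\lambda=\tfrac12Z\cdot\lambda,\qquad
Z=d\log|\lambda|^2+\zeta+\sigma(\Gamma_\sigma,\cdot).
\]

It suffices to treat a null $u\ge0$. It has a single zero, away from which
$u^{-2}\gamma$ is the flat metric of a stereographic chart. The normalized
coordinate frame $e_i$ of this chart has $\Gamma=\nabla\log u$. Choose $\lambda$
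with $|\lambda|^2=u$ and frame $R^{-1}e_i$. It is smooth on all of $\Sigma$,
because $ue_1$ is a holomorphic vector field with a double zero. Put
$\eta=d\log u+\zeta_0$. By \eqref{gauss} and $R^2+D=(\tr R)R$,
\[
Z=\eta+j/D+R^2\eta/D=\theta R\eta+j/D .
\]
Since $[u]=0$, identity \eqref{boost} says that
$u(\thb_0+\theta|\eta|^2)=2\dv_\sigma(uR\eta)$, where $uR\eta=uw+R\,du$ is
smooth. Therefore
\[
B(\lambda)=\int_\Sigma u\Big(\mu+\la R^{-1}j,\eta\ra
+\frac{|R^{-1}j|^2}{2\tr R}\Big)d\omega .
\]
In an eigenbasis of $R$ one checks that
\[
\frac{|R_s^{-1}j|^2}{\det R_s}+\frac d{ds}\,\frac{|R_s^{-1}j|^2}{2\tr R_s}
=\frac{|j|^2}{(\tr R_s)^2\det R_s}.
\]
Integrate this in $s$, and integrate by parts in \eqref{Q}. The result is
\begin{equation}\label{PB}
8\pi P(u)=B(\lambda)+\int_\Sigma\kappa|j|^2u\,d\omega,
\end{equation}
which proves \eqref{pos}.

If $P$ is not timelike, then $P(u)=0$ for some nonzero null $u$. So $j=0$, and
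$\lambda$ minimizes the nonnegative form $B$. Varying the modulus of $\lambda$
away from its zero gives $u(\thb+\theta|\eta|^2)=2\dv_\sigma(uR\eta)$, that is,
$\thb=\thb_0$. Varying the phase adds a $\sigma$-coexact form to $Z$ and gives
$d(uw+R\,du)=0$. Now $d(R\,du)=w\wedge du$ for $u\in\V$, so $dw=0$. By Lemma 2,
$Q=0$.

It follows from \eqref{B} and \eqref{PB} that every null $u$ yields a parallel
spinor $\psi$. Two of these with different zeros of $u$ are independent at every
point. They cannot both satisfy the condition imposed on another boundary
component, so $\partial\Omega=\Sigma$. Moreover $\hat\nabla$ is flat, so
$\mathrm{Rm}(v,v')=0$ for $v,v'$ tangent to $\Omega$. Then $G(n,n)=0$, and the
dominant energy condition forces $G=0$. The remaining curvature components
$\la\mathrm{Rm}(v,n)n,v'\ra$ are now determined by the Ricci tensor, and they
vanish too. \hfill$\square$

\section{Uniqueness of the charges}

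A competing definition may come with its own Minkowski space. We therefore
compare values only up to Poincar\'e transformations.

\textit{Definition 4 - A prescription assigns to each convex datum a pair
$(P,M)\in\Mink\times\Lambda^2\Mink$, up to Poincar\'e transformations that
preserve the time orientation, subject to three conditions.}

\textit{(a) The value is invariant under all diffeomorphisms of $\Sigma$ and all
rescalings of $L$. It becomes $(cP,c^2M)$ when the spacetime metric is multiplied
by a constant $c^2$, $c>0$.}

\textit{(b) Convex cuts of a flux-free null hypersurface have the same value.}

\textit{(c) Near the datum of the unit sphere of $\Mink$, the value has a
representative which is a $C^2$ function of the datum in some $C^k$ norm. It
vanishes on spheres in $\Mink$. Its derivative at each of them is $\Ql$, for a
suitable placement of that sphere in $\Mink$.}

\textit{Theorem 4 - The charges of Definition 2 form a prescription. Every
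prescription has the same $\la P,P\ra$ as they do on all convex data, and
coincides with them when $P$ is timelike or the datum comes from $\Mink$. In
particular, all prescriptions coincide on the spheres of Theorem 3.}

The proof needs a fact about the Lorentz group, regarded as the group of all
conformal maps of $S^2$. Let $E_k$ be the space of smooth functions of weight $k$.
For $m\in E_{-3}$, define $P(m)$ by \eqref{Q}. We identify $\g^*$ with
$\Lambda^2\Mink$. The potential $\fb$ acquires a sign under maps that reverse the
orientation.

\textit{Lemma 3 - Let $\Theta(m,\fb)$ be a continuous quadratic map from
$E_{-3}\times(E_1/\V)$ to $\g^*$. If $P(m)\wedge\Theta(m,\fb)$ is Lorentz
equivariant, it is zero.}

\textit{Proof.} We begin with two statements about the identity component of the
group. Recall that $\Delta(\Delta+2):E_1\to E_{-3}$ is equivariant, with kernel
$\V$ and image $E^0=\{P=0\}$. The rotation $\star$ makes $\g$ a complex Lie
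algebra.

(i) \emph{A continuous equivariant linear map from $E_1$ to a finite-dimensional
representation is zero.} Otherwise its transpose gives a nonzero
finite-dimensional invariant space of distributions of weight $-3$. These are
smooth, being finite sums of spherical harmonics. The translations of a
stereographic coordinate $x\in\mathbb C$ act unipotently and so fix a nonzero
element. That element is constant in the flat gauge. In the round gauge it grows
like $|x|^6$, a contradiction.

(ii) \emph{Every continuous equivariant bilinear map $b:E_1\times E_1\to\g^*$ is
of the form}
\[
b_z(f,f')(Y)=\int\big(\Delta(\Delta+2)f\big)\,\big((zY)\cdot f'\big)\,d\omega,
\qquad z\in\mathbb C,
\]
\emph{and is therefore antisymmetric.} Take $f,f'$ with compact support in a
stereographic chart, and take $Y$ constant in that chart. By translation
invariance, $b(\cdot,\cdot)(Y)$ has a kernel $\mathrm{Re}(Y\Phi(x-x'))$. By
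dilation and rotation invariance, the distribution $\Phi$ is homogeneous of degree
$-7$ and satisfies $\Phi(e^{i\phi}x)=e^{-i\phi}\Phi(x)$. Away from zero it is
thus a multiple of $\bar x|x|^{-8}$. This function has no homogeneous extension
across zero, because its product with $x^3\bar x^2$ has nonzero mean on the unit
circle \cite[Theorem 3.2.4]{Hormander}. So $\Phi$ is supported at zero, and is a
multiple of $\partial^3\bar\partial^2\delta$. This is the kernel of some $b_z$.
By equivariance, $z$ does not depend on the chart. The constant fields of the
charts with poles in a given open set span $\g$. Hence $b=b_z$ whenever $f$ and
$f'$ vanish on a common open set, and a partition of unity gives $b=b_z$.

Split $\Theta=\Theta_{20}(m)+\Theta_{11}(m,\fb)+\Theta_{02}(\fb)$ by degree. Each
part satisfies the hypothesis. Apply it to $m+\epsilon m'$ with $m\in E^0$, divide
by $\epsilon$, and let $\epsilon\to0$. As $P(m')$ is arbitrary, $\Theta$ itself is
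equivariant on $E^0\times E_1$. By (ii), $\Theta_{02}=0$, and $\Theta_{20}$
vanishes on $E^0$. For $m\in E^0$, $\Theta_{11}$ agrees with
\[
\Theta_z(m,\fb)(Y)=\int m\,\big((zY)\cdot\fb\big)\,d\omega
\]
for some $z$. Equivariance under a reflection forces $z$ to be imaginary.

Use the same formula to define $\Theta_z$ on $E_{-3}\times E_1$. Then
$P\wedge(\Theta_{11}-\Theta_z)$ depends on $m$ only through $P$. As a linear
function of $\fb$, it vanishes by (i). Now take $\fb\in\V$. Then $\Theta_{11}=0$,
while $\Theta_z$ is a fixed nonzero multiple of $\mathrm{Im}\,z$ times the Hodge
dual $*(P\wedge\fb)$. Since $P\wedge*(P\wedge\fb)$ is not identically zero, we get
$z=0$ and $P\wedge\Theta_{11}=0$.

Finally, for $m'\in E^0$, the difference
$P\wedge(\Theta_{20}(m+m')-\Theta_{20}(m))$ is linear in $m'$ and depends on $m$
only through $P$. It vanishes by (i). So $P\wedge\Theta_{20}$ is an equivariant
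polynomial in $P$. For timelike $P$, its value is a vector of $P\wedge\Lambda^2$
fixed by the rotations about $P$, and must be zero. \hfill$\square$

\textit{Proof of Theorem 4.} Property (a) of $Q$ is clear from the definition.
Properties (b) and (c) follow from Theorems 1 and 2, Lemma 2, and smoothness.

Let $F$ be any prescription, and write $y=(m,\fb)$. Small triples $(f,y,j)$
parametrize smoothly the data with $\gamma$ the standard metric and $R=1+S$. On
these data we regard $F$ and $Q$ as $C^2$ functions of $(f,y,j)$. Both vanish at
$(f,0,0)$, by Lemma 2. By (c) and Theorem 2, their derivatives there satisfy
$dF=\Pi_f\,dQ$ for a Poincar\'e transformation $\Pi_f$. Since $dQ$ is onto,
$\Pi_f$ depends continuously on $f$.

Take an arbitrary convex datum, with invariants $(f,y,j)$ and charges $(P,M)$.
Multiply the metric by a small $c^2$, and move along the flux-free hypersurface to
the cut where $\bar R=1$. By Theorem 1 we arrive at the datum $(cf,cy,c^2j)$. This
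already shows that $F=0$ on all data from $\Mink$. Taylor's formula about
$(cf,0,0)$ gives
\[
(\Pi_{cf}^{-1}F-Q)(cf,cy,c^2j)=c^2\big(\Theta'(y),\Theta(y)\big)+o(c^2),
\]
where $\Theta'$ and $\Theta$ are continuous quadratic maps. Undoing the scaling,
we see that the value of $F$ on the original datum has representatives converging
to
\[
(P,\ M+\Theta(y)).
\]
The squares of $P$ and of $P\wedge M$ are Poincar\'e invariants. So $F$ and $Q$
have the same $\la P,P\ra$. For timelike $P$, the two invariants and the time
orientation determine the orbit, and $F$ is the orbit of $(P,M+\Theta(y))$.

Applying a conformal map $\Lambda$ to $(f,y,j)$ amounts to a diffeomorphism and a
change of observer. By (a), the three-vectors $P\wedge(M+\Theta(y))$ and
$P\wedge(M+\Lambda^{-1}\Theta(\Lambda y))$ have the same square. Fix $y$ with $P$
timelike. By \eqref{I} we can choose $j$ so that $M=-\Theta(y)$. The metric is
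definite on $P\wedge\Lambda^2$, so
$P\wedge\Lambda^{-1}\Theta(\Lambda y)=P\wedge\Theta(y)$. Being polynomial, this
identity holds for all $y$. Lemma 3 now gives $P\wedge\Theta=0$. Hence $F$ and $Q$
have the same orbit whenever $P$ is timelike. \hfill$\square$

\noindent\textit{Remark - No prescription depends only on
$(\sigma,\theta,\zeta,\thb)$.} To see this, add a small nonzero trace-free tensor
to $\chi$ on the unit sphere. The form $B$ is unchanged and so remains
nonnegative. The divergence is injective on trace-free symmetric tensors on
$S^2$, so $j\ne0$ by \eqref{codazzi}. The mass is positive by \eqref{PB}, although
$(\sigma,\theta,\zeta,\thb)$ are those of a sphere in $\Mink$. Thus the shear
cannot be left out of a smooth, exactly conserved definition.

\section{Charges at null infinity}

\textit{Definition 5 - A vacuum null hypersurface $S^2\times[s_0,\infty)$, with
$s$ affine, is asymptotically flat if for some $0<\delta\le1$
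\[
\sigma=s^2\gamma_\infty+s\sigma_1+O(s^{1-\delta}),\quad
\zeta=\frac{\zeta_1}s+O(s^{-1-\delta}),\quad
\thb=-\frac2s+\frac{\thb_1}{s^2}+O(s^{-2-\delta}).
\]
Here $\gamma_\infty$ is a unit round metric, and the estimates persist under
angular derivatives and $s\partial_s$.}

This allows $\Psi_0=O(s^{-3-\delta})$. Peeling would require $O(s^{-5})$, while
the rate in \cite{CK} is $\delta=\frac12$. We say that cuts
$\Sigma_i=\{s=s_i\varphi_i\}$, with $s_i\to\infty$, have \emph{bounded shape} if
$\log\varphi_i$ is bounded in every $C^k$.

\textit{Theorem 5 - On an asymptotically flat vacuum null hypersurface, all ten
charges converge along every sequence of cuts of bounded shape, and the limit does
not depend on the sequence. In a Bondi--Sachs coordinate system with mass aspect
$m_B$, shear $C$ and angular momentum aspect $N$, normalized as in \cite{CWWY},
the limit is
\begin{equation}\label{scri}
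\frac1{8\pi}\int_{S^2}2m_B(u+Y\cdot f)
+\big(N-\tfrac14C\dv C-\tfrac1{16}d|C|^2\big)(Y),
\end{equation}
where $f$ is the potential of $S=\frac12C$.}

\textit{Proof.} Consider the flux-free model with $\gamma=\gamma_\infty$,
$R=s+\frac12\sigma_1$ and $j=0$, and with $m=m_\infty$ chosen to reproduce
$\thb_1$. It also reproduces $\zeta_1$, by the leading order of the equation for
$\zeta$ in \eqref{structure}. Rescale $\Sigma_i$ to unit size. By \eqref{cut}, its
true and model data then differ by $O(s_i^{-1-\delta})$, and stay in a compact set
of convex data. Smooth dependence and Theorem 1 give observers for which, in the
original scale,
\[
\gamma_i-\gamma_\infty=O(s_i^{-1-\delta}),\qquad
S_i-S_\infty,\ m_i-m_\infty=O(s_i^{-\delta}),\qquad j_i=O(s_i^{1-\delta}).
\]
We can choose $u_i\to u$, $f_i\to f$ and $Y_i=Y+O(s_i^{-1-\delta})$. The terms of
\eqref{Q} that contain $m$ converge, and $I(Y_i)-I(Y)\to0$ by \eqref{I}.

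It remains to treat $I(Y)$ for a fixed conformal Killing field $Y$ of
$\gamma_\infty$. Take any affine foliation and use the unnormalized metric
$\gamma=\chi\sigma^{-1}\chi$. Then
$\partial_s\log\sqrt{\det\gamma}=-\tr(\chi^{-1}\alpha)$, and \eqref{codazzi} and
\eqref{structure} give
\[
\frac d{ds}I(Y)=\int\la S,\nabla Y\ra\,d\omega
+\frac12\int\tr(\chi^{-1}\alpha)\dv_\sigma Y\,dA .
\]
The first term is $O(s^{-1-\delta})$, because $S=O(1)$ and the conformal class of
$\gamma$ is that close to the class of $\gamma_\infty$. In angular coordinates
$\alpha=O(s^{-1-\delta})$, and $\chi^{-1}$ is proportional to $\sigma^{-1}$ up to
$O(s^{-2})$. Since $\tr_\sigma\alpha=0$ in vacuum, we get
$\tr(\chi^{-1}\alpha)=O(s^{-3-\delta})$. The second term is thus
$O(s^{-1-\delta})$ too, and $I(Y)$ converges on the level sets. Fix
$0<\epsilon<\frac12\inf\varphi_i$. The same estimates hold for the foliation
$s=\epsilon s_i+s'(\varphi_i-\epsilon)$, $0\le s'\le s_i$, which joins a level set
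to $\Sigma_i$. So the limit along $\Sigma_i$ is the same.

With retarded time $\tau$, the Bondi--Sachs metric is
$-UVd\tau^2-2Ud\tau\,dr+\sigma(dx+Wd\tau,dx+Wd\tau)$. Here
$dA=r^2d\omega_\infty$, $\sigma=r^2\gamma_\infty+rC+O(1)$, and
\begin{gather*}
U=1-\frac{|C|^2}{16r^2}+O(r^{-3}),\qquad V=1-\frac{2m_B}r+O(r^{-2}),\\
W=\frac{\dv C}{2r^2}+\frac1{r^3}\big(\tfrac23N-\tfrac1{16}d|C|^2
-\tfrac12C\dv C\big)+O(r^{-4}).
\end{gather*}
For $L=U^{-1}\partial_r$, the spheres of constant $r$ have $\theta=2/(Ur)$,
$\thb=-2V/r-2\dv W$ and $2\zeta=U^{-1}\sigma(\partial_rW,\cdot)+d\log U$. Hence
\[
r^2\zeta=-\tfrac r2\dv C-N+\tfrac14C\dv C+\tfrac1{16}d|C|^2+o(1).
\]
We have $S\to\frac12C$, $w\to-\frac12\dv C$ and $j=o(r)$, so $m\to2m_B$. The area
form of the unnormalized $\gamma$ is $(1+O(r^{-3}))\,d\omega_\infty$, so
$\int\dv Y\,dA\to0$. Finally $\int(\dv C)(Y)=0$, and \eqref{scri} follows.
\hfill$\square$

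For a rotation, \eqref{scri} is, up to normalization, the angular momentum shown in
\cite{CWWY} to be supertranslation invariant. For a boost it is the center of mass
of \cite{CWWY}, without the terms that contain $\fb$. Theorem 4 thus derives that
angular momentum from axioms that mention neither null infinity nor
supertranslations.

\section{Charges at spatial infinity and the Einstein evolution}

As in \cite{CWY}, consider vacuum initial data that are asymptotically flat of
order one,
\[
g=\delta+g_1+g_2+o(r^{-2}),\qquad k=k_1+k_2+o(r^{-3}).
\]
The components of $g_l$ and $k_l$ are homogeneous of degrees $-l$ and $-l-1$. We
assume that the expansions can be differentiated, also in time when the data
evolve. Rescale a coordinate sphere to unit radius. Use the observer with
$\int x^i\,d\omega=0$, the adapted orthonormal basis of $\V$ nearest to $(1,x^i)$,
and the origin for which $f-1$ is orthogonal to $\V$. These choices are smooth and
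$O(3)$-equivariant. Let $J_i$ be the limiting angular momentum, and let $p^0C^i$ be
the limiting charge of the boost $x^i\partial_t+t\partial_i$, with $t=0$ on the
slice.

\textit{Theorem 6 - For such data all ten charges have finite limits, and $P$ tends
to the ADM energy-momentum $p^\nu$. If $p^0\neq0$, then under the vacuum evolution
with lapse $1+O(r^{-1})$ and shift $O(r^{-1})$, both with homogeneous leading terms,
\[
\partial_tC^i=p^i/p^0,\qquad \partial_tJ_i=0 .
\]
If $g_1$ is even and $k_1$ is odd, as in \cite{RT}, then $J_i$ is the ADM angular
momentum.}

\textit{Proof.} Put $h_l=(g_l,k_l)$. The rescaled data differ from flat data by
$h_1/r+h_2/r^2+o(r^{-2})$. By Theorem 2 and Taylor's formula, $P$ tends to
$\Ql(h_1,\cdot)$, which is the ADM expression. For a rotation or boost $K$,
\[
Q(K)=r\,\Ql(h_1,K)+\Ql(h_2,K)+q(h_1,K)+o(1),
\]
where $q$ is quadratic in $h_1$, and $\Ql$ is the surface integral over the unit
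sphere. Now $h_1$ solves the linearized vacuum constraints. Its surface integral is
therefore independent of the radius, and it is also proportional to the radius. So
$\Ql(h_1,K)=0$, and the limit is finite.

The evolution equations give $\partial_th_1=0$, so $q$ is constant in time. Up to
gauge terms they give $\partial_th_2=(2k_1,-\mathrm{Ric}'(g_1))$, where
$\mathrm{Ric}'$ is the linearized Ricci tensor. For a boost \cite{BOM},
\[
16\pi\Ql(h_2,K)=\int x^i(\dv g_2-d\tr g_2)(\nu)
-\big(g_2-(\tr g_2)\delta\big)(\partial_i,\nu).
\]
Replace $g_2$ by $2k_1$. The first term vanishes by the momentum constraint, and
the second gives $16\pi p^i$. For a rotation we obtain the flux of
$\mathrm{Ric}'(g_1)(K,\cdot)$. This tensor is trace-free, so it equals the
linearized Einstein tensor of $g_1$. Extending $g_1$ smoothly into the ball, we see
from the Bianchi identity that the flux is zero.

For the last statement we must show that $q=0$ for a rotation $Y_0$. The term that
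mixes $g_1$ with $k_1$ changes sign under $x\mapsto-x$, so it vanishes. We may thus
treat $g_1$ and $k_1$ separately. Let $\zeta$ and $\theta$ refer to $n+\nu$, and let
the observer be $e^\phi(n+\nu)$. To first order, $2\,\delta\bar R=-2\phi-\delta\theta$,
and \eqref{dm} gives $m=\tr_\Sigma k+(\Delta+2)\phi-\dv\zeta$. Let $Y$ be the Killing
field of $\gamma$ corresponding to $Y_0$. To second order,
\begin{equation}\label{second}
8\pi M(Y)=\int\big\{m\,Y_0(f)+\phi\,Y_0(\delta\theta)\big\}\,d\omega
-\int\zeta(Y)\,dA .
\end{equation}
Below we use that $Y_0$ is antisymmetric and commutes with $\Delta$.

Suppose $k=0$. Then \eqref{second} equals
$\int\phi\,Y_0\big((\Delta+2)f+\delta\theta\big)$. The Codazzi equation gives
$\mathrm{Ric}'(\nu,\cdot)=-\dv S-\frac12d\,\delta\theta$ on the sphere. The vector
field $\mathrm{Ric}'(x,\cdot)$ is divergence-free and homogeneous of degree $-2$, so
its tangential part is divergence-free on the sphere. By \eqref{divS},
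$(\Delta+2)f+\delta\theta$ is constant, and $q=0$.

Suppose $g=\delta$. Then $\sigma$ is round and $\delta\theta=\tr_\Sigma k$. With
$\xi=\nabla f+\star\nabla\fb$, we have
$\gamma=\sigma-\mathcal L_\xi\sigma+(\Delta f-2\,\delta\bar R)\sigma$ to first order.
The curvature condition and the normalizations force $2\,\delta\bar R=\Delta f$. So
$\delta\theta=-2\phi-\Delta f$, and $Y=Y_0+\nabla Y_0(f)+\star\nabla Y_0(\fb)$ up to
a first order Killing field. The integral of $\zeta$ against Killing fields is zero,
since $\Ql(h_1,K)=0$. After substitution in \eqref{second}, all terms cancel except
$-\int\zeta(\star\nabla Y_0(\fb))$. The tangential momentum constraint for $k_1$ says
that $\zeta+\dv S$ is exact. By \eqref{divS}, the remaining term is a multiple of
$\int\Delta(\Delta+2)\fb\;Y_0(\fb)$, which is zero. \hfill$\square$

\section{Properties of the quasi-local charges}

1. They are defined on every convex sphere in every spacetime. Their computation
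requires uniformization and one linear equation on the round sphere.

2. They are exactly conserved along flux-free null hypersurfaces. They vanish in
$\Mink$, and reduce to the Noether charges to first order. Among smooth covariant
functions of the datum, these properties determine the mass and the spin.

3. Under the dominant energy condition, the mass is positive unless the enclosed
region is flat. There is no exception for pp-waves.

4. They give the Misner--Sharp energy in spherical symmetry and the Komar angular
momentum in axial symmetry.

5. They converge at null infinity without peeling, independently of the shape of the
cuts. They converge at spatial infinity for all vacuum data of order one, where the
center of mass moves with velocity $p^i/p^0$.

6. The results concern convex spheres only, and no monotonicity is claimed. The
construction favors one null normal, so it is not symmetric under time reversal. At
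spatial infinity, its center of mass may differ from that of \cite{RT,BOM} by the
time-independent term $q$, which we have not evaluated for boosts.

\end{document}
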